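\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Pointwise variation of triple ergodic averages]{Pointwise variation of triple ergodic averages for commuting transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}


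\begin{abstract}
We show that multiple ergodic averages of three arbitrary commuting measure-preserving transformations converge almost everywhere, and we quantify this by a pointwise variation estimate. The proof combines energy decrement, a leave-one-out argument and an entropy inequality for Gram matrices.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $T_1,\dots,T_d$ are commuting measure-preserving transformations of a probability space $(X,\cF,\mu)$, not necessarily invertible. To a tuple $\mathbf f=(f_1,\dots,f_d)$ of functions on $X$ we associate the averages
\begin{equation}\label{mea}
M_n(\mathbf f)(\omega)=\frac1n\sum_{m=0}^{n-1}f_1(T_1^m\omega)\cdots f_d(T_d^m\omega)
\end{equation}
and their pointwise $\varrho$-variation
\[
V^\varrho(\mathbf f)(\omega)=\sup_{I,\ n_0<\dots<n_I}\Big(\sum_{i=1}^I|M_{n_i}(\mathbf f)(\omega)-M_{n_{i-1}}(\mathbf f)(\omega)|^\varrho\Big)^{1/\varrho}.
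\]
Our main result concerns $d=3$.

\begin{theorem}\label{thm:ergodic}
There is an absolute constant $\varrho_0$ with the following property. If $1\le p<\infty$ and $\varrho>\varrho_0p$, then there is $C>0$ such that
\[
\|V^\varrho(f_1,f_2,f_3)\|_{L^p(X)}\le C
\]
for all commuting measure-preserving transformations $T_1,T_2,T_3$ of a probability space $X$ and all measurable functions with $|f_1|,|f_2|,|f_3|\le1$.
\end{theorem}

\begin{corollary}\label{cor:ae}
Let $T_1,T_2,T_3$ be commuting measure-preserving transformations of a probability space $X$. If $f_i\in L^{p_i}(X)$ and $1/p_1+1/p_2+1/p_3\le1$, then $M_n(f_1,f_2,f_3)$ converges almost everywhere.
\end{corollary}

Convergence of \eqref{mea} in norm is due to Conze and Lesigne \cite{CL84} for $d=2$ and to Tao \cite{T08} in general, with further proofs in \cite{Au10}, \cite{H09} and \cite{W12}. It was quantified by norm-variation estimates in \cite{DKST19} for $d=2$, in \cite{DST23} for $d=3$, and in \cite{DDRST26} for all $d$. Durcik and \v Skreb \cite{DS19} obtained such estimates for cubic averages. In all these results the lengths $n_i$ are the same for every point, and no pointwise conclusion follows.

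Almost everywhere convergence was proved by Bourgain \cite{B90} for two powers of a single transformation, and variation estimates in that case are in \cite{DOP17} and \cite{BD26}. Recent preprints treat three powers of a single transformation (\cite{O26a}, see also \cite[Section 2]{O26b}) and any number of powers of a mixing transformation \cite{O26b}. Convergence is also known for distal systems \cite{HSY19}, \cite{DoS18}, and for polynomial iterates of distinct degrees \cite{KMT22}, \cite{KMPWW24}. For the triangular Hilbert transform, the singular integral analogue of the case $d=2$, pointwise variation estimates were proved in \cite{O26c}. For general commuting transformations, \cite{DS19} records the almost everywhere convergence of \eqref{mea} as open for every $d\ge2$; see also the surveys \cite{K26} and \cite{M26}.

Corollary \ref{cor:ae} answers this question for $d\le3$. We do not settle $d\ge4$: Lemma \ref{lem:gram} below is specific to products of two functions, and longer averages would need a substitute for it. The exponent $\varrho_0$ produced by the proof is large, and we have not tried to lower it.

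We deduce Theorem \ref{thm:ergodic} from a statement on the group $G=\Z/2^K\Z$, identified with $\{0,\dots,2^K-1\}$. Let $x=(x_1,x_2,x_3)$ be uniformly distributed on $G^3$ and put $x_0=x_1+x_2+x_3\in G$. For $0\le k\le K$, let $I_i^k$ be the dyadic interval of length $2^{K-k}$ containing $x_i$. We call $k$ the \emph{time} and write $\la f\ra_k$ for the mean of $f(z)$ over $z\in I_0^k$. Given $F_1,F_2,F_3:G^3\to[-1,1]$, set
\[
A_k(x)=\big\la F_1(\cdot,x_2,x_3)\,F_2(\cdot,x_1,x_3)\,F_3(\cdot,x_1,x_2)\big\ra_k .
\]
For distinct $i,j\in\{1,2,3\}$, an \emph{$ij$-clock} is a random set $\cT$ of times such that the event $k\in\cT$ is determined by $x_i$, $x_j$ and $I_0^k$. The \emph{size} of a random set of times is its expected cardinality. A sequence $(B_k)$ is \emph{$\lambda$-stable off} a set $\cS$ if $|B_k-B_{k'}|\le\lambda$ whenever $k<k'$ and $(k,k']\cap\cS=\emptyset$. If this is required only for $k,k'\in\cT$, we say that it is $\lambda$-stable \emph{on} $\cT$ off $\cS$.

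\begin{theorem}\label{thm:model}
There is an absolute constant $C$ with the following property. For all $K$, all $F_1,F_2,F_3:G^3\to[-1,1]$ and all $0<\lambda\le1/2$, there is a union $\cS$ of a $12$-clock, a $13$-clock and a $23$-clock, of size at most $\lambda^{-C}$, such that with probability at least $1-\lambda$ the sequence $(A_k)$ is $\lambda$-stable off $\cS$.
\end{theorem}

Section \ref{sec:model} contains the proof of Theorem \ref{thm:model}. The statement is trivial with clocks of size $K+1$. We show that clocks of size $n$ can be replaced by clocks of size $(\lambda^{-1}\log n)^C$, and iteration removes the dependence on $K$. The replacement has two steps. A structure theorem for two functions first reduces matters to clocks that depend on a single coordinate. At the times of such a clock, the dependence of $A_k$ on one variable can be encoded by a few labels from a set of size $n^C$. A logarithmically small random sample of the labels turns out to suffice for approximating the remaining function, and an entropy inequality controls the averages that are left.

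Several ingredients have well-known ancestors. Our approximations are time-dependent forms of the energy decrement proof of weak regularity \cite{FK99}, \cite{TTV09}, and the reduction to fewer functions by tests taken from larger scales follows Tao \cite{T08} and Walsh \cite{W12}. Lemma \ref{lem:loo} adapts the leave-one-out argument from the theory of sample compression, see \cite{FW95}. The entropy in Lemma \ref{lem:gram} is modelled on the lower bound of Kerenidis and de Wolf \cite{KW04} for two-query locally decodable codes. Traces of convex functions of Gram matrices are also the main tool in \cite{O26c}. We use no result from these papers. The passage to ergodic averages is carried out in Section \ref{sec:transfer}.

\section{Proof of Theorem \ref{thm:model} using energy decrement estimates}\label{sec:model}

In this section $C$ stands for absolute constants whose values may differ between occurrences. Functions are real-valued, and \emph{$1$-bounded} means bounded by one in absolute value. The \emph{weight} of a linear combination is the sum of the absolute values of its coefficients. Most statements involve parameters $0<\lambda\le1/2$ and $n\ge1$, and we put
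\[
\Lambda=\lambda^{-1}\log(3n).
\]
An event is \emph{negligible} if its probability is $O(\lambda)$. Where a statement claims errors and exceptional probabilities at most $\lambda$, we prove them to be $O(\lambda)$. This suffices, since $\lambda$ may be replaced by a small multiple.

Suppose that an adapted construction creates a number of objects with expectation at most $N$. To \emph{cap} this number is to halt the construction when the number reaches $N/\lambda$. The construction stays adapted, the number is then bounded at every point, and the points at which it is halted form a negligible set. Claims about a capped construction are made outside this set.

Put $U_k=I_0^k\times I_3^k$ and write $[f]_k$ for the mean of $f(z,y)$ over $U_k$. We use the filtrations
\[
\cF^{ij}_k=\sigma(x_i,x_j,I_0^k),\qquad \cG^1_k=\sigma(x_1,U_k),\qquad \cG^2_k=\sigma(x_2,U_k).
\]
Any three of $x_0,\dots,x_3$ are independent and uniform. Hence $I_0^{k+1}$ is a uniformly random half of $I_0^k$ given $\cF^{ij}_k$, and $U_{k+1}$ is a uniformly random quarter of $U_k$ given $\cG^i_k$. If the intervals of three coordinates at time $k$ are prescribed, there are at most three possibilities for the fourth. We call them \emph{candidates}.

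An \emph{$i$-clock} is a set of times adapted to $\sigma(x_i,I_0^k,I_j^k)$ for some $j\in\{1,2,3\}\setminus\{i\}$.

\begin{lemma}\label{lem:clocks}
\textup{(a)} An $i$-clock of size $n$ is contained in an $i$-clock of size at most $3n$ for either choice of $j$. In particular, it is contained in an $ij$-clock of that size for either $j$.

\textup{(b)} If $\cT$ is an $i$-clock or an $ij$-clock of size $n$, then $\cT^+=\cT\cup\{k:k+1\in\cT\}$ is contained in a clock of the same type and of size at most $5n$.

\textup{(c)} If $(B_k)$ is $\lambda$-stable off $\cS\cup\cT$, and $\lambda$-stable on $\cT^+$ off $\cS'$, then it is $3\lambda$-stable off $\cS\cup\cS'$.

\textup{(d)} Let $n(\lambda)\ge1$ be a bounded function on $(0,1/2]$ such that
\[
n(\lambda)\le\big(\lambda^{-1}\log(3n(\lambda/C_0))\big)^{C_0}
\]
for some $C_0\ge1$. Then $n(\lambda)\le\lambda^{-\gamma}$, where $\gamma$ depends only on $C_0$.
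\end{lemma}

\begin{proof}
(a) For fixed $x_i$, the size is the sum of $4^{-k}$ over the pairs $(I_0^k,I_j^k)$ at which $k$ belongs to the clock. Replace each pair by the at most three pairs formed by $I_0^k$ and a candidate for the remaining interval.

(b) Add the times $k$ at which the conditional probability of $k+1\in\cT$ is positive. It is then at least $1/4$.

(c) Suppose that $(k,k']$ avoids $\cS\cup\cS'$ and meets $\cT$, first at $j$ and last at $j'$. Compare $B_k$, $B_{j-1}$, $B_{j'}$ and $B_{k'}$.

(d) The number $\gamma=\sup_\lambda\log n(\lambda)/\log(1/\lambda)$ is finite, and $\log(3n(\lambda/C_0))\le(2+\gamma)C_0/\lambda$. Thus $\gamma\le2C_0+C_0\log_2((2+\gamma)C_0)$, which bounds $\gamma$.
\end{proof}

By (a), we take $1$-clocks and $2$-clocks to be adapted to $\cG^1$ and $\cG^2$. We refer to an application of (b) and (c) as \emph{removing} the clock $\cT$.

We next describe the basic approximation scheme. Let $V_k$ be $I_0^k$ or $U_k$, and fix a filtration in which $V_{k+1}$ is a uniformly random dyadic child of $V_k$. Let $f$ be a $1$-bounded function that is known at a stopping time. A \emph{learner} for $f$ with threshold $0<\eta\le1/2$ starts at that time with $\hat f=0$. A $1$-bounded function $\psi$, called a \emph{test}, is \emph{violated} at time $k$ if the mean of $(f-\hat f)\psi$ over $V_k$ exceeds $\eta$ in absolute value. An \emph{update} with a violated test adds $\pm\eta\psi$ to $\hat f$, with the sign of that mean. After every $\lceil2\eta^{-2}\rceil$ updates, $\hat f$ is reset to zero. All choices are adapted. Several updates may occur at one time, and the value of $\hat f$ at time $k$ is its value after all of them. The learner is \emph{eager} for a class of tests if at each time it updates until none of them is violated.

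\begin{lemma}\label{lem:learner}
The function $\hat f$ is a combination of the tests used, of weight at most $2/\eta$. At most $C\eta^{-2}$ updates occur at any one time. Conditionally on the information at the starting time, the total number of updates has expectation at most $C\eta^{-2}$, and for $t\ge1$ it exceeds $Ct\eta^{-2}$ with probability at most $2^{-t}$.
\end{lemma}

\begin{proof}
The mean of $(f-\hat f)^2$ over $V_k$ is a nonnegative martingale between updates, and an update lowers it by at least $\eta^2$. At the start and after a reset it is at most one. So the expected number of updates up to the next reset is at most $\eta^{-2}$, and a further reset has conditional probability at most $1/2$. After a reset, at most $\eta^{-2}$ updates occur at the same time.
\end{proof}

Learners belonging to different points can be made to share their tests. We split three of the coordinates into $(a,u,b)$ and choose a filtration $\cH$ in one of the following ways.
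\begin{itemize}
\item[(P1)] $u=(x_0,x_3)$, $b=x_2$, $a$ is absent, $\cH=\cG^1$; or the same with the indices $1$ and $2$ interchanged.
\item[(P2)] $u=x_0$, $b=(x_2,x_3)$, $a$ is absent, $\cH=\cG^1$.
\item[(P3)] $u=x_0$, $b=x_3$, $a=x_1$ or $a=x_2$, $\cH=\cF^{12}$.
\end{itemize}
Let $V_k$ and $J_k$ be the dyadic boxes containing $u$ and $b$. In each case $\cH_k$ determines $a$ and $V_k$. Given $\cH_k$, the variable $b$ lies in one of at most three boxes and takes each value with probability at most $1/|J_k|$.

Suppose that some learners with threshold $\eta$ run in the filtration $\sigma(a,b,V_k)$, and that their expected number is at most $D$. Each has an adapted set $\Theta$ of $1$-bounded functions of $u$, its \emph{factors}. Let $\Phi$ be a set of $1$-bounded functions of $(u,b)$ and let $\delta>0$. For each value of $a$, go through the boxes $V\times J$ in order of decreasing size, and in each box repeat the following step as long as possible.
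\begin{quote}
Find $\phi\in\Phi$ such that, for more than $\delta|J|$ values $b\in J$, some learner has a violated test $\phi(\cdot,b)\theta$ with $\theta\in\Theta$. Create a new \emph{label} $\ell$, put $\phi_\ell=\phi$, and let every such learner make one update with such a test.
\end{quote}
The learners make no other updates. We call this construction a \emph{pool}. The label $\ell$ belongs to the given value of $a$ and is \emph{born} in $V\times J$, at the corresponding time $k_\ell$. It is \emph{held} by the points of this box at which an update was made, and $H_\ell$ denotes the event that $x$ holds $\ell$. The holders of a label are thus fixed at its birth.

A label is \emph{near} $x$ if it belongs to the value $a$ of $x$ and was born in a box $V_k\times J$, with $J$ at most two boxes away from $J_k$ in each coordinate. It is \emph{visible} if its box contains $x$ with positive probability given $\cH_{k_\ell}$. Held labels are visible, and visible labels are near.

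\begin{lemma}\label{lem:pool}
\textup{(a)} The expected number of held labels is at most $CD\eta^{-2}$, and that of near labels is at most $CD\eta^{-2}/\delta$.

\textup{(b)} Let $\cT$ be an $\cH$-adapted set of times of size at most $n$. At each time $k$ choose at most $N$ functions in $\Phi$, depending on $\cH_k$ and $J_k$. The probability that at some time in $\cT$ a learner has a violated test $\phi(\cdot,b)\theta$, with $\phi$ among the chosen functions and $\theta\in\Theta$, is at most $3nN\delta$.
\end{lemma}

\begin{proof}
Every label is held by more than a proportion $\delta$ of its box, so Lemma \ref{lem:learner} shows that the construction terminates and gives (a). When a box is finished, each $\phi$ gives a violated test for at most $\delta|J|$ values of $b$. Hence the conditional probability of the event in (b) at time $k$, given $\cH_k$, is at most $3N\delta$. Sum over $k\in\cT$.
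\end{proof}

The learners may also depend on a random parameter $\xi$ independent of $x$, if the proportion $\delta$ is measured in $(b,\xi)$. The lemma remains true, and the labels and their functions do not depend on $\xi$.

The logarithmic gain comes from the next two lemmas. In (P1) and (P3) let $x_i=b$ and $\cH'=\cH$. In (P2) let $x_i=x_2$ and $\cH'=\cF^{13}$. For $k\ge k_\ell$ define
\begin{align*}
\nu_k(\ell)&=\max_{k_\ell\le j\le k}\PP(H_\ell\,|\,\cH'_j),\\
\nu^*_k(\ell)&=\max_{k_\ell\le j\le k}2^{j-K}\#\{t\in E_\ell:|t-x_i|\le2^{K-j+1}\}.
\end{align*}
Here distances are cyclic, and $E_\ell$ is the set of $t$ for which $\ell$ is held when $x_i$ is replaced by $t$ in the triple $(a,u,b)$. Both quantities are zero for $k<k_\ell$.

\begin{lemma}\label{lem:majorant}
We have $\nu_k(\ell)\le\nu^*_k(\ell)$, and $\nu^*$ is adapted to $\sigma(a,b,V_k)$. If the expected numbers of near and held labels are at most $N\ge1$ and $D'$, then
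\[
\E\sum_\ell\nu^*_K(\ell)\le C(D'+1)\log(3N).
\]
The same holds if the holders of each label are restricted to a subset fixed at its birth.
\end{lemma}

\begin{proof}
Given $\cH'_j$, the set $E_\ell$ is known, and $x_i$ takes each value with probability at most $2^{j-K}$, in an interval of length at most $2^{K-j+1}$. This gives the first claim. Let $r_\ell$ be the probability of the box of $\ell$ and write $\PP(H_\ell)=r_\ell q_\ell$. As a function of $x_i$, $\nu^*_K(\ell)$ is bounded by $5$, vanishes outside the fivefold dilate of the box, and is dominated by a multiple of the Hardy--Littlewood maximal function of $\mathbf 1_{E_\ell}$. The weak $(1,1)$ inequality and concavity give $\E\nu^*_K(\ell)\le Cr_\ell q_\ell\log(e/q_\ell)$. Now sum over $\ell$, using $\sum r_\ell\le N$, $\sum r_\ell q_\ell\le D'$ and
\begin{equation}\label{qlogq}
q\log(e/q)\le(q+N^{-1})\log(eN),\qquad 0<q\le1.\qedhere
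\end{equation}
\end{proof}

Now consider one learner with threshold $\eta$ in a filtration $\cH'$, and a finite ordered set of labels. Suppose that each label has a birth time $k_\ell$, an event $H_\ell$, and an adapted nondecreasing process $\nu_k(\ell)$ with
\[
\PP(H_\ell\,|\,\cH'_k)\le\nu_k(\ell)\qquad(k\ge k_\ell).
\]
Take \emph{marks} $\xi_\ell$, uniform on $[0,1]$ and independent of each other and of $x$. Fix $m\ge1$, and call $\ell$ \emph{available} at time $k\ge k_\ell$ if $\xi_\ell\le m\nu_k(\ell)$. Suppose that at each step a fixed adapted rule, which depends on the marks only through the earlier updates, names some labels as eligible and assigns a violated test to each. The learner updates with the test of the first eligible label that is available, if there is one. The \emph{$\ell$-forced run} is the same procedure with $\ell$ declared available from its birth.

\begin{lemma}\label{lem:loo}
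The probability that, for some $\ell$, the event $H_\ell$ occurs and the $\ell$-forced run differs from the actual run is at most $C\eta^{-2}/m$.
\end{lemma}

\begin{proof}
Let $\tau$ be the first time at which the $\ell$-forced run uses $\ell$. It is a stopping time that does not depend on $\xi_\ell$. The two runs agree up to that step. If $\tau<\infty$ and $\xi_\ell\le m\nu_\tau(\ell)$, they agree throughout, and the actual run uses $\ell$. Therefore
\begin{align*}
\PP(H_\ell,\text{ the runs differ})&\le\E\big[\nu_\tau(\ell);\ \tau<\infty,\ m\nu_\tau(\ell)<1\big]\\
&\le m^{-1}\PP(\text{the actual run uses }\ell).
\end{align*}
Sum over $\ell$ and apply Lemma \ref{lem:learner}.
\end{proof}

\subsection{Two functions: stability and structure}

Let $f_1(u,x_1)$ and $f_2(u,x_2)$ be $1$-bounded, where $u=(z,y)\in G^2$. We regard them as random functions of $u$. Let $\cC$ be either $\{1\}$ or the set of products $\alpha(z)\beta(y)$ of $1$-bounded functions, and put
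\[
\|f\|_k=\sup_{\theta\in\cC}|[f\theta]_k|.
\]
Note that $\cC$ is closed under multiplication.

For $i=1,2$, a \emph{list for $x_i$} of length $N$ is a family of $N$ random $1$-bounded functions of $u$, each of which becomes known at a $\cG^i$-stopping time, possibly infinite. A member of such a list can be viewed as one fixed function of $(u,x_i)$: on each square where it becomes known it has the value it is given there, and elsewhere it is zero. From its stopping time on, this does not change it on $U_k$.

A \emph{model of complexity $N$} is a process
\[
\Xi_k=\sum c\,\theta_1\theta_2,
\]
where $\theta_i\in\cC$ runs over the known members of a list for $x_i$ of length at most $N$. The coefficients $c$ are determined by $x_1,x_2,U_k$, have weight at most $N$, and change only at the times of a $1$-clock and a $2$-clock of size at most $N$.

\begin{lemma}\label{lem:local}
For every $1$-clock or $2$-clock $\cT$ of size at most $n$, there is a model of complexity $\Lambda^C$ and weight at most $\lambda^{-C}$ such that, with probability at least $1-\lambda$, we have $\|f_1f_2-\Xi_k\|_k\le\lambda$ for all $k\in\cT$.
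\end{lemma}

\begin{proof}
By symmetry we may take a $1$-clock. Form a pool of type (P1) with one learner for $f_2$, threshold $\lambda$, factors $\cC$ and $\delta=\lambda/n$, where $\Phi$ consists of all $1$-bounded functions of $u$. Then $\hat f_2$ is a combination of functions $\phi_\ell\theta$, with $\ell$ held and $\theta\in\cC$, of weight at most $2/\lambda$. By Lemma \ref{lem:pool} with $\phi=f_1$, outside a negligible set $\|f_1(f_2-\hat f_2)\|_k\le\lambda$ on $\cT$.

In $\cG^1$ run a learner for $f_1$ with threshold $\lambda^2$, eager for the tests $\phi_\ell\theta$ with $\theta\in\cC$ and $\ell$ available. Here we use $\nu$ from Lemma \ref{lem:majorant} and $m=\lambda^{-5}$. In the $\ell$-forced run no test $\phi_\ell\theta$ stays violated after the birth of $\ell$. By Lemma \ref{lem:loo}, outside a negligible set the same is true of the actual run for all held $\ell$. Hence $\|(f_1-\hat f_1)\hat f_2\|_k\le2\lambda$ for all $k$.

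The product $\hat f_1\hat f_2$ is a combination, of weight at most $4\lambda^{-3}$, of functions $\phi_\ell\phi_{\ell'}\theta\theta'$ in which
\begin{equation}\label{pairs}
\ell\text{ is held}\qquad\text{and}\qquad\xi_{\ell'}\le m\nu^*_k(\ell').
\end{equation}
Given the marks, both conditions are adapted to $\cG^2$. By Lemmas \ref{lem:pool} and \ref{lem:majorant}, the expected number of labels that ever satisfy either one is at most $\Lambda^C$. Cap both numbers. For each pair satisfying \eqref{pairs}, run in $\cG^2$ a learner for $\phi_\ell\phi_{\ell'}$ with threshold $\lambda^4$, eager for $\cC$. Substituting the results into $\hat f_1\hat f_2$ causes an error at most $4\lambda$. Cap the total number of updates in each of the two filtrations, and fix marks for which the exceptional set is negligible. This gives the model.
\end{proof}

Let $\Box_k(g_1,g_2,g_3,g_4)$ be the mean of $g_1(z,y)g_2(z,y')g_3(z',y)g_4(z',y')$ over $(z,y),(z',y')\in U_k$, and put $\Box_k(g)=\Box_k(g,g,g,g)$. When $\cC$ is the set of products, we have
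\begin{equation}\label{box}
|\Box_k(g_1,\dots,g_4)|\le\|g_i\|_k\prod_{j\ne i}\|g_j\|_\infty,\qquad\|g\|_k^4\le\Box_k(g).
\end{equation}
The first inequality follows by fixing the opposite corner, and the second by applying the Cauchy--Schwarz inequality twice.

\begin{lemma}\label{lem:two}
Let $B_k$ be $[f_1f_2]_k$ or $\Box_k(f_1f_2)$. There is a union $\cS$ of a $1$-clock and a $2$-clock, of size at most $\lambda^{-C}$, such that with probability at least $1-\lambda$ the sequence $(B_k)$ is $\lambda$-stable off $\cS$.
\end{lemma}

\begin{proof}
It suffices to prove the following.
\begin{itemize}
\item[$(*)$] For every $1$-clock or $2$-clock $\cT$ of size at most $n$, there is such a union of size at most $\Lambda^C$ off which $(B_k)$ is $\lambda$-stable on $\cT$, with probability at least $1-\lambda$.
\end{itemize}
Indeed, let $n(\lambda)\ge1$ be the least size bound for which the conclusion of the lemma holds, so that $n(\lambda)\le K+1$. Start from the corresponding clocks and remove each of the two by $(*)$. This gives $n(C\lambda)\le(\lambda^{-1}\log(3n(\lambda)))^C$, and Lemma \ref{lem:clocks}(d) applies.

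For $B_k=[f_1f_2]_k$, claim $(*)$ is Lemma \ref{lem:local} with $\cC=\{1\}$, because the model is then a number that changes only at its clocks. This proves the first case.

For the second, use Lemma \ref{lem:local} with products four times, obtaining models $\Xi^1,\dots,\Xi^4$. Take the accuracy of $\Xi^j$ to be $\lambda$ divided by the product of the weight bounds of the preceding models. These accuracies are at least $\lambda^C$. By \eqref{box}, outside a negligible set,
\[
|B_k-\Box_k(\Xi_k^1,\dots,\Xi_k^4)|\le4\lambda\qquad(k\in\cT).
\]
Expanding the models, the last form becomes a combination of weight $\lambda^{-C}$ of products of four means, one in each of $z,z',y,y'$. Each mean has the form $[g_1g_2]_k$, where $g_i$ belongs to a list for $x_i$, and there are at most $\Lambda^C$ of them. Apply the first case to each, with $\Lambda^{-C}$ in place of $\lambda$, and add the clocks of the four models. This proves $(*)$.
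\end{proof}

We can now approximate $f_1f_2$ at all times.

\begin{lemma}\label{lem:structure}
Let $\cC$ be the set of products. There is a model of complexity $\lambda^{-C}$ such that, with probability at least $1-\lambda$, we have $\|f_1f_2-\Xi_k\|_k\le\lambda$ for all $k$.
\end{lemma}

\begin{proof}
Put $b_1=\lambda^{-2}$, $b_2=\lambda^{-4}$ and $\eta=\lambda^{28}$. We modify the learner so that its remainder stays bounded. It maintains a decomposition $f_i=\hat f_i+R_i+e_i$, starting from $R_i=f_i$. A test is violated if $|[R_i\psi]_k|>\eta$. An update moves $\pm\eta\psi$ from $R_i$ to $\hat f_i$, then truncates $R_i$ to $[-b_i,b_i]$ and adds the excess to $e_i$. There are no resets.

Let $\bar e_i$ be the sum of the absolute values of all excesses so far. If $t'$ is the truncation of $t$, then $t'^2+2b_i|t-t'|\le t^2$. So $[R_i^2+2b_i\bar e_i]_k$ is a martingale between updates and drops by at least $\eta^2$ at each update. Consequently the expected number of updates is at most $\eta^{-2}$. By Doob's inequality, outside a negligible set,
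\[
[|e_1|]_k\le\lambda,\qquad[|e_2|]_k\le\lambda^3\qquad\text{for all }k.
\]

Use these learners in two pools of type (P1), one for each $f_i$, with factors $\cC$ and with $\Phi$ the set of all $1$-bounded functions of $u$. The parameter $\delta$ is chosen below. Lemma \ref{lem:pool} holds with the same proof. Cap the number of updates at $D=\lambda^{-C}$. The successive values of $R_i/b_i$ then form a list for $x_i$ of length at most $D+1$.

Apply the second case of Lemma \ref{lem:two} to each pair of members of these two lists, with $\eta/(D+1)^2$ in place of $\lambda$. Add the update times and the time $0$ to the resulting clocks. We obtain a $1$-clock and a $2$-clock whose sizes are bounded by a number $n=\lambda^{-C}$ that does not depend on $\delta$. We take $\delta=\lambda/n$.

Apply Lemma \ref{lem:pool}(b) to the pool of $f_2$ with $\phi=R_1/b_1$, and to the pool of $f_1$ with $\phi=R_2/b_2$. Outside a negligible set, $\|R_1R_2\|_k\le b_2\eta$ at all times of the two clocks. By \eqref{box}, $\Box_k(R_1R_2)\le(b_1b_2)^4\eta=\lambda^4$ at these times. By stability, $\Box_k(R_1R_2)\le2\lambda^4$ at all times, and so $\|R_1R_2\|_k\le2\lambda$. Since
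\[
f_1f_2=\hat f_1f_2+R_1\hat f_2+(e_1f_2+R_1e_2+R_1R_2),
\]
it remains to approximate the first two terms.

The function $\hat f_1$ is a combination of weight at most $D$ of functions $\phi_\ell\theta$, where $\theta$ belongs to a list for $x_1$ and $\ell$ is visible in $\cG^2$. For each visible $\ell$, run in $\cG^2$ a learner for $\phi_\ell f_2$ with threshold $\lambda/D$, eager for $\cC$. Likewise, for each visible label $\ell$ of the other pool and each value of $R_1$, run in $\cG^1$ a learner for $\phi_\ell R_1/b_1$ with threshold $\lambda/(Db_1)$, eager for $\cC$. The expected total number of updates is at most $\lambda^{-C}$. Capping it and substituting gives the model.
\end{proof}

\subsection{Many pairs of functions: an entropy estimate}

Applying Lemma \ref{lem:two} to each pair from two lists gives clocks of polynomial size. The next lemma assigns to each single function a clock of polylogarithmic size that serves for all its partners.

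\begin{lemma}\label{lem:gram}
Let $\cT$ be a $1$-clock of size at most $n$. Let $(g_i)$ and $(h_j)$ be lists for $x_1$ and $x_2$, of length at most $n$, consisting of functions of $z$ alone. There are $1$-clocks $\cS_i$ and $2$-clocks $\cS'_j$, each with at most $\Lambda^C$ elements at every point, such that the following holds with probability at least $1-\lambda$. For all $i,j$, the sequence $\la g_ih_j\ra_k$ is $\lambda$-stable off $\cS_i\cup\cS'_j$ on the times of $\cT$ at which both functions are known.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to one family of functions.} Form a pool of type (P1) with a learner for each $h_j$, threshold $\lambda$, the single factor $1$ and $\delta=\lambda/n^2$, where $\Phi$ consists of the $1$-bounded functions of $z$. For each $g_i$, run in $\cG^1$ a learner with threshold $\lambda^2$, eager for the functions $\phi_\ell$ with $\ell$ visible. Outside a negligible set,
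\[
|\la g_ih_j\ra_k-\la\hat g_i\hat h_j\ra_k|\le3\lambda
\]
for all $i,j$ and all $k\in\cT$ at which both are known. By the tail bound in Lemma \ref{lem:learner}, we may also assume that every learner makes at most $\Lambda^C$ updates. The mean $\la\hat g_i\hat h_j\ra_k$ is a combination of weight at most $4\lambda^{-3}$ of means $\la\phi_v\phi_{v'}\ra_k$, where $v,v'$ are near labels.

Near labels are adapted to $\mathcal L_k=\sigma(U_k,I_2^k)$. Cap their number at $N=(n/\lambda)^C$, number them in order of birth, and put $\phi_v=0$ before the birth of $v$. We will find $\mathcal L$-adapted sets $\cR_v$, each with at most $R=\Lambda^C$ elements, such that outside a negligible set
\begin{equation}\label{gramclaim}
\la\phi_v\phi_{v'}\ra_k\text{ is $\lambda^4$-stable off }\cR_v\cup\cR_{v'}\text{ once $v$ and $v'$ are born}.
\end{equation}

\emph{Step 2: the entropy.} We define adapted weights $w_v=w_v(k)\ge1$, with $w_v(0)=1$. Put
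\[
W=W_k=\big(\sqrt{w_vw_{v'}}\,\la\phi_v\phi_{v'}\ra_k\big)_{v,v'},\qquad Z_k=\sum_vw_v,
\]
and $\mathcal E(W)=\tr\big((1+W)\log(1+W)\big)$. Replacing $I_0^k$ by its two halves, with the weights and functions unchanged, gives positive semidefinite matrices $W\pm H$. Let $S$ be the symmetric solution of $H=S(1+W)+(1+W)S$, and set
\[
y_v=y_v(k)=\min\big(1,\ 2(S(1+W)S)_{vv}/w_v\big).
\]
By the Cauchy--Schwarz inequality and $(1+W)_{vv}\le2w_v$,
\begin{equation}\label{vertex}
|H_{vv'}|/\sqrt{w_vw_{v'}}\le\sqrt{y_v}+\sqrt{y_{v'}}.
\end{equation}
The truncation of $y_v$ is harmless here, since the left side is at most one.

In an eigenbasis of $W$, with eigenvalues $m_i$, define
\[
q(W)=\sum_{i,j}\frac{H_{ij}^2}{2+m_i+m_j}=\max_{S'}\big(2\tr(S'H)-2\tr(S'(1+W)S')\big),
\]
the maximum being over symmetric matrices. It is attained at $S$, so that $q(W)=2\tr(S(1+W)S)\ge\sum_vw_vy_v$. For $|s|\le1$ we have $1+W+sH\le2(1+W)$, and the variational formula gives $q(W+sH)\ge q(W)/2$. The divided differences of $\log(1+t)$ satisfy
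\[
\frac{\log(1+t)-\log(1+t')}{t-t'}\ge\frac2{2+t+t'}\qquad(t,t'\ge0).
\]
The usual formula for the second derivative of a trace function therefore yields $\frac{d^2}{ds^2}\mathcal E(W+sH)\ge2q(W+sH)\ge q(W)$. By Taylor's formula,
\begin{equation}\label{gain}
\tfrac12\mathcal E(W+H)+\tfrac12\mathcal E(W-H)-\mathcal E(W)\ge\tfrac12\sum_vw_vy_v.
\end{equation}

Let $L=8+8\log(1+3N/\lambda)$ and $w_v(k+1)=w_v(k)\exp(y_v(k)/L)$. The nonzero eigenvalues of $W$ are those of the operator $\sum_vw_v\phi_v\otimes\phi_v$. Hence neither an increase of the weights nor a birth decreases $\mathcal E$. Also
\[
0\le\mathcal E(W_k)\le Z_k(1+\log(1+Z_k)),\qquad Z_{k+1}-Z_k\le\frac2L\sum_vw_vy_v.
\]
Let $\tau$ be the first time at which $Z_k\ge N/\lambda$, or $K$ if there is none. Then $Z_\tau\le3N/\lambda$, and \eqref{gain} gives
\[
\E Z_\tau\le N+\frac4L\,\E\,\mathcal E(W_\tau)\le N+\frac12\E Z_\tau.
\]
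So outside a set of probability $2\lambda$ we have $Z_K<N/\lambda$, and then
\[
\sum_ky_v(k)\le L\log(N/\lambda)\qquad\text{for every }v.
\]

\emph{Step 3: proof of \eqref{gramclaim}.} Let $\vartheta=c\lambda^8/\log(N/\lambda)$ with $c>0$ small. Put $k+1$ in $\cR_v$ when adding $y_v(k)$ makes the partial sum of $y_v$ reach a new multiple of $\vartheta$. Keep only the first $R=\lceil L\log(N/\lambda)/\vartheta\rceil$ elements; outside a negligible set nothing is discarded.

Once $v$ and $v'$ are born, $\la\phi_v\phi_{v'}\ra_k$ is a martingale with conditionally symmetric increments. By \eqref{vertex}, their squares are at most $2(y_v+y_{v'})$. Start it at the later birth or at a time of $\cR_v\cup\cR_{v'}$, and stop it just before the next such time, which is predictable. The squared increments then sum to at most $4\vartheta$. By the maximal Azuma--Hoeffding inequality, the martingale moves by more than $\lambda^4/2$ with probability at most $2\exp(-\lambda^8/(32\vartheta))$. A union bound over the at most $N^2(2R+1)$ choices proves \eqref{gramclaim}.

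\emph{Step 4: the clocks.} The sets $\cR_v$ are $2$-clocks. To obtain $1$-clocks, regard the set attached to a label $\ell$ as a family of boxes $U\times I_2$, with at most $R$ members on each chain. Let $\cR'_\ell$ consist of the times $k$ at which $U_k\times I_2$ is in this family for some candidate $I_2$ of $(U_k,I_1^k)$. Then $\cR'_\ell$ contains $\cR_\ell$ and is adapted to $\sigma(U_k,I_1^k)$.

Given $(U_k,I_1^k)$, the expected number of later elements of $\cR'_\ell$ is at most $9R$. Indeed, they come from boxes of the family lying in at most three boxes of time $k$, and each such box is compatible with at most three intervals $I_1$. Iterating Markov's inequality, we get $|\cR'_\ell|\le CtR$ except with conditional probability $2^{-t}$, given $(U_{k_\ell},I_1^{k_\ell})$. The expected number of labels whose box is a candidate at birth is at most $CN$. So outside a negligible set, $|\cR'_\ell|\le\Lambda^C$ for all visible labels.

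Let $\cS_i$ consist of the update times of $\hat g_i$ and, for each label $\ell$ used by $\hat g_i$, the elements of $\cR'_\ell$ from its first use on. Define $\cS'_j$ in the same way from $\hat h_j$ and $\cR_\ell$. Keep only the first $\Lambda^C$ elements of each. The lemma follows from Step 1 and \eqref{gramclaim}.
\end{proof}

\subsection{Three functions: removal of a \texorpdfstring{$12$}{12}-clock}

From now on we regard $F_1,F_2,F_3$ as random functions of $z$.

\begin{lemma}\label{lem:pair}
Let $\cT$ be a $12$-clock of size at most $n$. There are a $12$-clock of size at most $\lambda^{-C}$, and a $1$-clock and a $2$-clock of size at most $(n/\lambda)^C$, such that with probability at least $1-\lambda$ the sequence $(A_k)$ is $\lambda$-stable on $\cT$ off their union.
\end{lemma}

\begin{proof}
Put $\Psi(z,y)=F_2(z,x_1,y)F_1(z,x_2,y)$ and $\Psi_y=\Psi(\cdot,y)$, so that $A_k=\la F_3\Psi_{x_3}\ra_k$. Let $\delta=\lambda/n$. Apply Lemma \ref{lem:structure} to $\Psi$ with $\kappa=\delta\lambda^5$ in place of $\lambda$. This gives a model $\Xi$ of complexity $N\le(n/\lambda)^C$.

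Given $\cF^{12}_k$, the variable $x_3$ is uniform on an interval of length $2^{K-k}$. Each dyadic interval $J$ of that length in which $x_3$ may lie determines $\Xi_k$ on $I_0^k\times J$. Call $J$ \emph{good} if the error of the model on this square is at most $\kappa$. Outside a negligible set, $I_3^k$ is good for all $k$.

In $\cF^{12}$ run a learner for $F_3$ with threshold $\lambda$, eager for the tests
\[
v=\frac1{|Y|}\sum_{y\in Y}\Psi_y,\qquad Y\subset J,\quad|Y|\ge\delta|J|,\quad J\text{ good}.
\]
Its update times form the required $12$-clock. In a good $J$, fewer than $2\delta|J|$ points $y$ have $|\la(F_3-\hat F_3)\Psi_y\ra_k|>\lambda$. Hence, outside a negligible set,
\[
|A_k-\la\hat F_3\Psi_{x_3}\ra_k|\le\lambda\qquad(k\in\cT).
\]

When a test $v$ is used at time $k$, let $\tilde v$ be the mean of $\Xi_k(\cdot,y)$ over $y\in Y$. Then $\la|v-\tilde v|\ra_k\le\kappa/\delta=\lambda^5$. By Doob's inequality, this mean later exceeds $\lambda^2$ with conditional probability at most $\lambda^3$. The expected number of updates is $O(\lambda^{-2})$. So outside a negligible set we may replace every $v$ in $\hat F_3$ by $\tilde v$, at the cost of an error $2\lambda$.

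Each $\tilde v$ is a combination of weight at most $N$ of products $\alpha_1(z)\alpha_2(z)$. Here $\alpha_i$ is the $z$-factor of a member of the list for $x_i$, which became known on a square $I_0^j\times J$ with $J$ equal or adjacent to $I_3^j$. All such factors are adapted to $\cG^i$, and their expected number is at most $3N$. After capping, they form lists of length $N'\le(n/\lambda)^C$.

Apply Lemma \ref{lem:structure} again, with $\kappa'=\lambda^3/(nNN'^2)$ in place of $\lambda$, to get a model $\Xi'$. Suppose that $J$ is good for $\Xi'$. For each pair $\alpha_1,\alpha_2$, the mean over $y\in J$ of
\[
|\la\alpha_1\alpha_2(\Psi-\Xi'_k)(\cdot,y)\ra_k|
\]
is at most $\kappa'$. By Markov's inequality, outside a negligible set this quantity is at most $\lambda^2/N$ at $y=x_3$, for all pairs and all $k\in\cT$.

It follows that on $\cT$, up to an error $O(\lambda)$, $A_k$ is a combination of weight $(n/\lambda)^C$ of means
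\[
\la\alpha_1\alpha'_1\cdot\alpha_2\alpha'_2\ra_k,
\]
where $\alpha'_i$ is the $z$-factor of a member of the list for $x_i$ in $\Xi'$. The coefficients change only at the updates of $\hat F_3$ and at the clocks of $\Xi'$. There are at most $(n/\lambda)^C$ such means. Apply the first case of Lemma \ref{lem:two} to each, with $(\lambda/n)^C$ in place of $\lambda$.
\end{proof}

\subsection{Three functions: removal of a \texorpdfstring{$1$}{1}-clock}

\begin{lemma}\label{lem:single}
Let $\cT$ be a $1$-clock of size at most $n$. There is a union $\cS$ of a $12$-clock, a $13$-clock and a $23$-clock, of size at most $\Lambda^C$, such that with probability at least $1-\lambda$ the sequence $(A_k)$ is $\lambda$-stable on $\cT$ off $\cS$.
\end{lemma}

\begin{proof}
The first three steps make the dependence on $x_3$ pass through labels. When we apply Lemma \ref{lem:pool}(b) to a pool of type (P3), we enlarge $\cT$ to a $12$-clock by Lemma \ref{lem:clocks}(a).

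\emph{Step 1: approximation of $F_1$.} Form a pool of type (P2) with one learner for $F_1$, threshold $\lambda$, the single factor $1$ and $\delta=\lambda/n$. Let $\Phi$ consist of the products $g(z,x_3)h(z,x_2)$ of $1$-bounded functions. For fixed $x_1$, the function $F_2F_3$ belongs to $\Phi$. So outside a negligible set,
\[
|A_k-\la\hat F_1F_2F_3\ra_k|\le\lambda\qquad(k\in\cT).
\]
Here $\hat F_1$ is a combination of weight at most $2/\lambda$ of functions $g_\ell h_\ell$ with $\ell$ held. Cap the number of labels visible in $\cG^1$ at $N_1=(n/\lambda)^C$.

\emph{Step 2: approximation of $F_2$.} Give the labels $\ell$ marks $\xi_\ell$, and define availability by $\nu$ from Lemma \ref{lem:majorant} and $m=\lambda^{-5}$. This is adapted to $\cF^{13}$. Form a pool of type (P3) with $a=x_1$, random parameter $\xi$ and $\delta=\lambda/(nN_1)$, where $\Phi$ consists of the $1$-bounded functions of $z$. Its learners are for $F_2$ and have threshold $\lambda^2$. The \emph{actual} learner has as factors the functions $g_\ell(\cdot,x_3)$ with $\ell$ available, and it always uses the first such factor that gives a violated test. We also include the $\ell$-forced run of this learner for each visible $\ell$. We denote the labels of this pool by $s$ and their functions by $P_s$.

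Apply Lemma \ref{lem:pool}(b) with the at most $N_1$ functions $h_\ell(\cdot,x_2)F_3(\cdot,x_1,x_2)$. Outside a negligible set, the test $g_\ell h_\ell F_3$ is not violated in the $\ell$-forced run at any time of $\cT$ after the birth of $\ell$. The functions $P_s$ do not depend on the marks, so Lemma \ref{lem:loo} applies. It shows that outside a negligible set the forced runs of all held $\ell$ coincide with the actual run. Thus
\[
|\la\hat F_1(F_2-\hat F_2)F_3\ra_k|\le2\lambda\qquad(k\in\cT).
\]
The function $\hat F_2$ is a combination of weight at most $2\lambda^{-2}$ of functions $g_{\ell'}P_s$, and each $\ell'$ occurring in it satisfies
\begin{equation}\label{avail}
\xi_{\ell'}\le m\nu^*_k(\ell').
\end{equation}

By Lemma \ref{lem:majorant} and Markov's inequality, we can fix the marks so that the exceptional set is negligible, and so that both the expected number of updates of the actual run and the expected number of labels ever satisfying \eqref{avail} are at most $\Lambda^C$. From now on, $x$ holds $s$ if its actual run uses $s$. Cap the number of labels $s$ born on each chain of boxes at $N_2=(n/\lambda)^C$.

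\emph{Step 3: elimination of $x_3$.} Holding $\ell$ and condition \eqref{avail} are both adapted to $\cF^{23}$. Cap the numbers of such labels $\ell$ and $\ell'$ at $\Lambda^C$. Form a pool of type (P3) with $a=x_2$ and a learner for $g_\ell h_\ell g_{\ell'}$ for each such pair. Take threshold $\lambda^4$, the single factor $1$ and $\delta=\lambda/(nN_2)$, and let $\Phi$ consist of the $1$-bounded functions of $z$. We denote the labels of this pool by $t$ and their functions by $Q_t$.

Apply Lemma \ref{lem:pool}(b) with the functions $P_sF_3$. Outside a negligible set we obtain
\begin{equation}\label{labelled}
\Big|A_k-\sum_{s,t}c_k(s,t)\la F_3P_sQ_t\ra_k\Big|\le C\lambda\qquad(k\in\cT).
\end{equation}
The sum is over held labels born by time $k$, and it has weight at most $8\lambda^{-7}$. The coefficients change only at the updates of $\hat F_1$, $\hat F_2$ and the learners of this step. These times form a $13$-clock and a $23$-clock of size at most $\Lambda^C$, which we put into $\cS$.

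Capping once more, we may assume that every point holds at most $D=\Lambda^C$ labels $s$ and at most $D$ labels $t$, and that at most $N=(n/\lambda)^C$ labels of each kind are born on each chain. The processes $\nu(s)$ and $\nu(t)$ are adapted to $\cF^{12}$, whereas $\nu^*(s)$ is adapted to $\cF^{13}$ and $\nu^*(t)$ to $\cF^{23}$. By Lemma \ref{lem:majorant},
\begin{equation}\label{starmass}
\E\sum_s\nu^*_K(s)+\E\sum_t\nu^*_K(t)\le\Lambda^C.
\end{equation}

\emph{Step 4: approximation of $F_3$.} A pair $(s,t)$ is born at the later of the two birth times. From then on, let $\nu_k(s,t)$ be the running maximum of the martingale $\PP(H_s\cap H_t\,|\,\cF^{12}_k)$. If this martingale starts at $q$, Doob's inequality bounds the conditional expectation of its maximum by $q\log(e/q)$. The expected sum of the starting values is at most $D^2$. A starting value can be positive only if the later label is visible and the earlier one lies on its chain, so the expected number of positive starting values is at most $CN^2$. By \eqref{qlogq} with $N^2$ in place of $N$,
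\[
\E\sum_{s,t}\nu_K(s,t)\le\Lambda^C.
\]

Let $L$ be this bound divided by $\lambda$. Let $\sigma_s$ be the first time at which $\sum_t\nu_k(s,t)>L\nu_k(s)$, and define $\sigma_t$ symmetrically. Then
\[
\sum_s\PP(H_s,\ \sigma_s<\infty)\le\sum_s\E[\nu_{\sigma_s}(s);\ \sigma_s<\infty]\le\frac1L\,\E\sum_{s,t}\nu_K(s,t)\le\lambda,
\]
and likewise for $t$. Put $\tilde\nu_k(s,t)=\nu_j(s,t)$ with $j=\min(k,\sigma_s-1,\sigma_t-1)$, which is zero if $j$ precedes the birth. This process is nondecreasing and dominates the conditional probability of the event $H_s\cap H_t\cap\{\sigma_s=\sigma_t=\infty\}$. Moreover,
\begin{equation}\label{marginals}
\sum_t\tilde\nu_k(s,t)\le L\nu^*_k(s),\qquad\sum_s\tilde\nu_k(s,t)\le L\nu^*_k(t).
\end{equation}

Give the pairs new marks $\xi'$, and define availability by $\tilde\nu$ and $m'=\lambda^{-17}$. In $\cF^{12}$ run a learner for $F_3$ with threshold $\lambda^8$, eager for the tests $P_{s'}Q_{t'}$ with $(s',t')$ available. By Lemma \ref{lem:loo} and Markov's inequality, for all $x$ outside a negligible set the following holds with probability at least $1/2$ in $\xi'$:
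\begin{equation}\label{third}
|\la(F_3-\hat F_3)P_sQ_t\ra_k|\le\lambda^8\quad\text{for all held $s,t$ and all $k$ from their births on}.
\end{equation}
When \eqref{labelled} and \eqref{third} hold, $A_k$ is within $O(\lambda)$ of a combination of weight at most $16\lambda^{-15}$ of means
\begin{equation}\label{final}
\la P_sP_{s'}\cdot Q_tQ_{t'}\ra_k,
\end{equation}
where $s,t$ are held and $(s',t')$ is available.

All four labels in \eqref{final} are near. After capping, the products $P_sP_{s'}$ over pairs of near labels form a list for $x_1$ of length $(n/\lambda)^C$, and the products $Q_tQ_{t'}$ form such a list for $x_2$. Lemma \ref{lem:gram}, with $\lambda^{16}$ in place of $\lambda$, gives $1$-clocks $\cS_{s,s'}$ and $2$-clocks $\cS'_{t,t'}$ with at most $\Lambda^C$ elements. Outside a negligible set, every mean \eqref{final} is $\lambda^{16}$-stable on $\cT$ off $\cS_{s,s'}\cup\cS'_{t,t'}$ once its labels are born. These clocks and the exceptional set do not depend on $\xi'$.

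\emph{Step 5: averaging over the marks.} Let $Y^{12}_k$ be the expectation in $\xi'$ of the number of updates of $\hat F_3$ up to time $k$. Put
\[
Y^{13}_k=m'L\sum_{j\le k}\ \sum_{\substack{s\text{ held}\\k_s\le j}}\ \sum_{s':\,j\in\cS_{s,s'}}\nu^*_j(s'),
\]
and define $Y^{23}_k$ in the same way from the labels $t$. Each $Y^{ij}$ is nondecreasing and adapted to $\cF^{ij}$. By Lemma \ref{lem:learner} and \eqref{starmass}, $\E Y^{ij}_K\le\Lambda^C$. Add to $\cS$ the times at which one of the three processes $\lfloor8Y^{ij}_k\rfloor$ increases. The size of $\cS$ is still at most $\Lambda^C$.

Fix $x$ outside the negligible sets above, and let $k<k'$ be times in $\cT$ such that $(k,k']$ avoids $\cS$. We estimate probabilities in $\xi'$. The probability that $\hat F_3$ is updated in $(k,k']$ is at most $Y^{12}_{k'}-Y^{12}_k<1/8$. Consider next the event that $\cS_{s,s'}$ meets $(k,k']$ for some held $s$ born by time $k$ and some pair $(s',t')$ available at time $k$. By \eqref{marginals}, its probability is at most
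\[
\sum_s\sum_{s'}m'L\,\nu^*_k(s')\,|\cS_{s,s'}\cap(k,k']|\le Y^{13}_{k'}-Y^{13}_k<1/8.
\]
The same bound holds for the clocks $\cS'_{t,t'}$.

Since $1/2+3/8<1$, there are marks for which \eqref{third} holds and none of these three events occurs. For these marks, $A_k$ and $A_{k'}$ are approximated by the same combination of the means \eqref{final}, and each mean changes by at most $\lambda^{16}$. Hence $|A_k-A_{k'}|=O(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $n(\lambda)\ge1$ be the least size bound for which the conclusion holds for the given functions. Then $n(\lambda)\le K+1$. Start from three clocks that realize $n=n(\lambda)$. The setting is symmetric in the indices $1,2,3$, so we can remove each of the three by Lemma \ref{lem:pair}. This leaves $ij$-clocks of size at most $\lambda^{-C}$ and six $i$-clocks of size at most $(n/\lambda)^C$. Remove each of those six by Lemma \ref{lem:single}.

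After these nine removals, $(A_k)$ is $C\lambda$-stable with probability at least $1-C\lambda$, off a union of $ij$-clocks of size at most $(\lambda^{-1}\log(3n))^C$. Thus
\[
n(C\lambda)\le\big(\lambda^{-1}\log(3n(\lambda))\big)^C,
\]
and Lemma \ref{lem:clocks}(d) completes the proof.
\end{proof}

\section{Transference: Theorem \ref{thm:ergodic} from Theorem \ref{thm:model}}\label{sec:transfer}

By splitting into real and imaginary parts, we may assume that the $f_i$ take values in $[-1,1]$. The process $(f_i(T_1^{m_1}T_2^{m_2}T_3^{m_3}\omega))_{i,m}$ is stationary and extends to a stationary process indexed by $m\in\Z^3$. So we may also assume that the $T_i$ are invertible. Write
\[
a_m(\omega)=f_1(T_1^m\omega)f_2(T_2^m\omega)f_3(T_3^m\omega),\qquad M_n=M_n(\mathbf f).
\]
For a sequence $b=(b_n)$, let $\cN_\lambda(b)$ be the supremum of the numbers $q$ for which there are indices $n_1<n'_1\le n_2<\dots\le n_q<n'_q$ with $|b_{n'_i}-b_{n_i}|>\lambda$ for all $i$.

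Let $t=(t_0,t_1,\dots)$ be a sequence of independent uniform binary digits. Put $t^{(j)}=\sum_{i<j}t_i2^i$ and
\[
B_j(\omega,t)=2^{-j}\sum_{m=0}^{2^j-1}a_{m-t^{(j)}}(\omega).
\]
This is the mean of $a_m$ over a random interval of length $2^j$ containing $0$. We first show that
\begin{equation}\label{dyadicjump}
(\mu\times\PP)\big(\cN_\lambda(B)>\lambda^{-C}\big)\le6\lambda\qquad(0<\lambda\le1/2).
\end{equation}

Fix $K$, a point $\omega$ and $c\in\{0,1,2\}$. Using representatives in $\{0,\dots,2^K-1\}$, define
\[
F_1(z,x_2,x_3)=f_1\big(T_1^{z+c2^K-x_2-x_3}T_2^{x_2}T_3^{x_3}\omega\big),
\]
and define $F_2,F_3$ symmetrically. If $x_1+x_2+x_3=x_0+c2^K$ in $\Z$, then
\[
A_{K-j}(x)=B_j(T_1^{x_1}T_2^{x_2}T_3^{x_3}\omega,t)\qquad(0\le j\le K),
\]
where $t^{(K)}=x_0$. By Theorem \ref{thm:model} and Markov's inequality, $\cN_\lambda(A)\le\lambda^{-C}$ outside a set of $x$ of probability $2\lambda$. Sum over $c$ and integrate in $\omega$. The pair $(T_1^{x_1}T_2^{x_2}T_3^{x_3}\omega,x_0)$ is distributed as the product of $\mu$ and the uniform measure. Letting $K\to\infty$ proves \eqref{dyadicjump}.

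Next we fix $\omega$ and compare $B$ with $M$. Let $r$ be the least integer with $2^{-r}\le\lambda/128$. Suppose that $j\ge2r$, $2^{j-1}<n\le2^j$, $|\beta|\le1$ and $|M_n-\beta|\ge\lambda/2$. We claim that
\begin{equation}\label{witness}
|B_{j'}(\omega,t^*)-\beta|>\lambda/32\quad\text{for some }j'\in[j-r,j]\text{ and some }t^*.
\end{equation}
Suppose not, and put $\sigma(v)=\sum_{0\le m<v}(a_m-\beta)$. Let $j-r<j'\le j$ and $2^{j'-1}<v\le2^{j'}$. The interval $[v-2^{j'-1},v)$ is the difference of $[v-2^{j'},v)$ and $[v-2^{j'},v-2^{j'-1})$, both of which contain $0$. So $|\sigma(v)-\sigma(v-2^{j'-1})|\le2^{j'}\lambda/16$. Iterating gives
\[
|\sigma(n)|\le2^j\lambda/8+2^{j-r+1}<n\lambda/2,
\]
a contradiction. This proves \eqref{witness}. If $t$ agrees with $t^*$ in the digits $j-2r,\dots,j-1$, then $B_{j'}(\omega,t)$ and $B_{j'}(\omega,t^*)$ differ by at most $2^{1-r}\le\lambda/64$. Hence, conditionally on the digits below $j-2r$, we have $|B_{j'}-\beta|>\lambda/64$ with probability at least $4^{-r}$.

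Now take $q$ pairs $n<n'$ as in the definition of $\cN_\lambda(M)$. For each pair choose $j_1,j_2$ with $2^{j_1-1}<n\le2^{j_1}$ and $2^{j_2-1}<n'\le2^{j_2}$. Since $|M_{n+1}-M_n|\le2/(n+1)$, each pair has $\log(n'/n)\ge\lambda/2$. Keeping every $\lceil Cr/\lambda\rceil$-th pair, we make the intervals $[j_1-2r,j_2]$ disjoint and nonnegative.

For a kept pair, condition on the digits below $j_1-2r$ and put $\beta=B_{j_1-2r}$. One of $M_n,M_{n'}$ is at distance at least $\lambda/2$ from $\beta$. So with conditional probability at least $4^{-r}\ge\lambda^2/C$, the sequence $B$ has a jump larger than $\lambda/64$ within $[j_1-2r,j_2]$. This event depends only on the digits below $j_2$. Thus $\cN_{\lambda/64}(B)$ stochastically dominates a binomial variable with mean at least $\lambda^4q/C-1$. By Chebyshev's inequality and \eqref{dyadicjump}, there is an absolute constant $C_0$ such that
\begin{equation}\label{jump}
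\mu\big(\cN_\lambda(M)>\lambda^{-C_0}\big)\le C\lambda\qquad(0<\lambda\le1/2).
\end{equation}

Let $\varrho_0=C_0+1$ and $\varrho>\varrho_0p$. For an integer $l\ge1$, estimate \eqref{jump} shows that outside a set of measure $C2^{-l}$ we have $\cN_{2^{-j}}(M)\le2^{C_0\max(j,l)}$ for all $j\ge1$. On the complement of that set,
\[
V^\varrho(\mathbf f)^\varrho\le\sum_{j\ge1}2^{(2-j)\varrho}\cN_{2^{-j}}(M)\le C4^\varrho2^{C_0l}.
\]
Therefore $\mu(V^\varrho(\mathbf f)>C2^{C_0l/\varrho})\le C2^{-l}$. Since $C_0p/\varrho<1$, summing over $l$ proves Theorem \ref{thm:ergodic}.

A sequence of finite $\varrho$-variation converges, so Corollary \ref{cor:ae} holds for bounded functions. In general, choose $q_i\le p_i$ with $1/q_1+1/q_2+1/q_3=1$, and let $\mathbf f^{(N)}$ be the tuple of truncations of the $f_i$ at height $N$. H\"older's inequality in the averaging variable and the maximal ergodic theorem show that $\sup_n|M_n(\mathbf f)-M_n(\mathbf f^{(N)})|$ tends to zero in measure as $N\to\infty$. Hence $M_n(\mathbf f)$ is a Cauchy sequence almost everywhere, which proves the corollary.

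\end{document}
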